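\documentclass[abstract=true, DIV=12]{scrartcl}

\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{introconjecture}[introtheorem]{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\An}{\mathrm{An}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
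\newcommand{\map}{\mathrm{map}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Man}{\mathrm{Man}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\Pn}{\mathrm{Pn}}
\newcommand{\PSh}{\mathrm{PSh}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Kinv}{\mathrm{K}^{\mathrm{inv}}}
\newcommand{\Ath}{\mathrm{A}}
\newcommand{\Lth}{\mathrm{L}}
\newcommand{\Jsp}{\mathrm{J}}
\newcommand{\Qu}{\mathrm{Q}}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\grp}{\mathrm{grp}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\title{Embedding calculus for diffeomorphisms and the fiber of the cyclotomic trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Given a compact connected smooth manifold $M$ of even dimension $d \ge 56$, we compute the fiber of the map from its diffeomorphism group to the embedding calculus approximation, integrally and in all degrees, in terms of a limit of Grothendieck--Witt spectra.
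  At odd primes this limit is the sum of the L-theory of $\ZZ[\pi_1 M]$ and the self-dual part of the fiber of the cyclotomic trace $\mathrm K \to \TC$ of that ring.
  We first write the fiber as a limit of diffeomorphism groups, indexed by the ways of puncturing a $4$-manifold.
  We then show that the difference between manifolds and their surgery kernels disappears in this limit.
\end{abstract}

\tableofcontents

\section{Introduction}

For a compact smooth manifold $M$, the framed configuration spaces of $M$ assemble into a presheaf on the category of finite disjoint unions of discs.
Its homotopy automorphisms relative to the boundary form the \emph{embedding calculus approximation} $T_\infty \Diff_\partial(M)$ of Goodwillie--Weiss \cite{Wei99,GW}.
This is an object of homotopy theory, and what it misses about diffeomorphisms is measured by
\[ \cat F(M) \coloneqq \fib \bigl( \Diff_\partial(M) \longrightarrow T_\infty \Diff_\partial(M) \bigr), \]
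the loop space of the \emph{Disc-structure space} of Krannich--Kupers \cite{KK}.
They proved that, in dimensions at least $5$, the latter is an infinite loop space that depends only on the dimension and the tangential $2$-type of $M$.
Their work does not say which infinite loop space it is.

There is a reason to expect trace methods in the answer.
In a range of degrees, manifold bundles are governed by the fiberwise A-theory Euler characteristic and its self-dual refinement \cite{DWW,WW}.
Naef--Stoll \cite{NS1,NS2} constructed a rational model for its image in topological Hochschild homology.
They observed that their resulting model for THH-simple structures closely matches the part of loop order $\le 1$ of Willwacher's graph complex \cite{Wil} for embedding calculus.
This suggests that embedding calculus retains the part of algebraic K-theory that is visible to the trace.
We make this precise.
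Moreover we prove that, apart from surgery theory, the fiber of the trace is all that is lost, even beyond the concordance stable range.

\subsection*{Main result}

Let $M$ be connected.
Choose a closed connected stably parallelizable $4$-manifold $Y$ with a $2$-connected map $Y \to M$, for example the boundary of a parallelizable $5$-dimensional thickening of the $2$-skeleton of $M$.
For a finite union $U \subset Y$ of disjoint discs, write $Y_U$ for the complement of its interior.
Let $\GW(Y_U)$ be the quadratic Grothendieck--Witt spectrum of compact parametrized spectra over $Y_U$, twisted by the tangent bundle of $M$ (see Section~\ref{sec:GW}), and set
\[ \Jsp(M) \coloneqq \lim_U \GW(Y_U). \]

\begin{introtheorem}[see Theorem~\ref{thm:main}] \label{intro:main}
  Let $M$ be a compact connected smooth manifold of even dimension $d \ge 56$.
  Then there is an equivalence
  \[ \fib \bigl( \Diff_\partial(M) \to T_\infty \Diff_\partial(M) \bigr) \simeq \Omega^{\infty + 2} \Jsp(M). \]
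\end{introtheorem}

No localization, range of degrees, or condition on the fundamental group is involved.
At odd primes the spectrum $\Jsp(M)$ can be expressed in classical terms.
We write $\Kinv(R)$ for the fiber of the cyclotomic trace $\mathrm K(R) \to \TC(R)$, and $\Lth$ for projective quadratic L-theory.

\begin{introtheorem}[see Proposition~\ref{prop:J}] \label{intro:odd}
  Let $\pi$ be the fundamental group of $M$, $w$ its orientation character, and $p$ an odd prime.
  Then
  \[ \Jsp(M)^\wedge_p \simeq \Sigma^{-d} \Lth(\ZZ\pi, w)^\wedge_p \oplus \bigl( \Kinv(\ZZ\pi)^\wedge_p \bigr)^{hC_2} \]
  for an involution induced by duality.
  For even $d$, this spectrum depends only on $\pi$, $w$, and $d$ modulo $4$.
\end{introtheorem}

For the disc, $\cat F(D^d)$ is the $(d+2)$-fold loop space of $\mathrm{Aut}(E_d) / \mathrm{Top}(d)$, by \cite[\S 8]{KK} and work of Boavida de Brito--Weiss \cite{BW}.
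We thus obtain the following comparison between the homeomorphisms of $\RR^d$ and the automorphisms of the little $d$-discs operad.

\begin{introcorollary}
  For even $d \ge 56$ and $i \ge d + 3$, we have $\pi_i \bigl( \mathrm{Aut}(E_d) / \mathrm{Top}(d) \bigr) \cong \pi_{i-d} \Jsp(D^d)$.
\end{introcorollary}

\paragraph{Previous work.}
Weiss--Williams \cite{WW} describe automorphisms of manifolds by hermitian K-theory in the concordance stable range.
Beyond that range, most of what is known is rational and concerns discs and related manifolds.
Fresse--Turchin--Willwacher \cite{FTW} computed the automorphisms of the rationalized operad $E_d$ in terms of graph complexes, and Kupers--Randal-Williams \cite{KRW} computed the rational homotopy groups of $\Diff_\partial(D^{2n})$ outside of certain bands of degrees.
The proposal that the two differ rationally only by the L- and K-theory of $\ZZ$ is discussed by Randal-Williams \cite{RW}.
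The expectation of an answer in terms of these theories is thus not ours.
Our contribution is to prove an integral statement for arbitrary manifolds of large even dimension.

\paragraph{The proof.}
By the theorem of Krannich--Kupers we can replace $M$ by a disc bundle $X$ over $Y$.
The convergence of embedding calculus in codimension $\ge 3$ then identifies $\cat F(X)$ with the limit of the groups $\Diff_\partial(X|_{Y_U})$.
To study these groups, we use the method of Weiss \cite{Wei21}, developed further by Kupers \cite{Kup} and Krannich \cite{Kra}.
One takes connected sums with copies of $S^n \times S^n$, where $d = 2n$, applies the theorem of Galatius--Randal-Williams \cite{GRW}, and is left with comparing self-embeddings of a manifold to automorphisms of its surgery kernel.
The difference between these two is where graph complexes come from, and computing it integrally is out of reach.

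We show instead that this difference does not contribute to the limit over $U$.
The basic observation is that a functor of $U$ has vanishing limit if it is \emph{anchored}, meaning roughly that its classes are located at a non-empty set of boundedly many points of $Y_U$ (Lemma~\ref{lemma:vanishing}).
The layers of embedding calculus are anchored, but they are only defined once a manifold realizing the surgery kernel has been chosen.
The key step, Proposition~\ref{prop:descent}, removes this choice.
It cuts the layers into slices that occupy so few degrees that they descend uniquely, together with their anchors.
The basic observation also shows that $\TC(Y_U)$ has vanishing limit, which explains the appearance of $\Kinv$.
This last step is reminiscent of the infinitesimal K-theory of Corti\~nas \cite{Cor}.

\paragraph{Further directions.}
The parity of $d$ is needed to apply \cite{GRW}.
The bound $d \ge 56$ comes from the inequality \eqref{eq:slope}, and we have not optimized it.
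At the prime $2$ Theorem~\ref{intro:main} holds as stated, but we do not simplify the limit $\Jsp(M)$ further.
We expect the following.

\begin{introconjecture}
  Theorem~\ref{intro:main} holds for all $d \ge 5$, and $\Jsp(M)$ agrees at every prime with the fiber of the real cyclotomic trace of the quadratic Grothendieck--Witt theory of $\ZZ\pi$, shifted by $d$.
\end{introconjecture}

\section{Preliminaries}

In this section, we set up notation and state the results from the literature that we rely on.
We work with $\infty$-categories and call spaces \emph{animas}.
An anima or spectrum is \emph{$k$-connective} if its homotopy vanishes below degree $k$, and a map of animas is \emph{$k$-connected} if its fibers are $k$-connective.
We write $|\cat C|$ for the realization of an $\infty$-category and $\Sph[V]$ for the unreduced suspension spectrum.
The $\infty$-category of parametrized spectra over $V$ is denoted by $\Sp^V$, its unit by $\Sph_V$, and the fiberwise suspension spectrum of $V' \to V$ by $\Sph_V[V']$.

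\subsection{Manifold calculus} \label{sec:calculus}

\begin{notation}
  Let $W$ be a compact manifold of dimension $\ge 3$ and $\partial_0 W \subseteq \partial W$ a compact, possibly empty, submanifold of codimension $0$.
  We write $\Disc(W)$ for the $\infty$-category of embeddings into $W$, relative to $\partial_0 W$, of the disjoint union of a collar of $\partial_0 W$ and finitely many discs.
  The number of discs is the \emph{arity} of an object.
  For a presheaf $F$ on $\Disc(W)$, we write $T_m F$ for its limit over the objects of arity $\le m$, and $T_\infty F$ for its limit.
\end{notation}

The $\infty$-category $\Disc(W)$ is the localization, at the isotopy equivalences, of the poset of images of such embeddings.
It is sifted when $W$ is closed; see \cite[Proposition~2.19 and Corollary~3.22]{AF}.
The anima of its objects of arity $m$ is the unordered configuration space $B_m(W)$.
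For an object $D$ of arity $m$, we write $T_{m-1} F(D)$ for the limit of $F$ over the punctured cube obtained by omitting discs from $D$.
We use the following three facts.

\begin{enumerate}
  \item[(M1)]
  Each fiber of $T_m F \to T_{m-1} F$ is the anima of sections of a fibration over $B_m(W)$, prescribed near the fat diagonal and near $\partial_0 W$.
  The fiber of this fibration at $D$ is a fiber of $F(D) \to T_{m-1} F(D)$; see \cite[\S\S 8--10]{Wei99}.
  For $A \in \Sp^{B_m(W)}$ we write $\Gamma_c(A)$ for the corresponding spectrum of sections.
  It is the twisted cohomology of a finite CW-pair, so $\Gamma_c$ preserves colimits.
  If $W$ is obtained from a collar of $\partial_0 W$ by attaching handles of index $\le h$, then this pair has cohomological dimension $\le mh$.
  In that case passing to sections lowers connectivity by at most $mh$.

  \item[(M2)]
  If $h \le \dim W' - 3$, then the map $\Emb_{\partial_0}(W, W') \to T_\infty \Emb_{\partial_0}(-, W')$ is an equivalence \cite{GW,GK}.

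  \item[(M3)]
  Let $(V_i)$ be a poset of submanifolds of $V$ of codimension $0$, each containing a collar of $\partial_0 V$.
  Suppose that, for every set of at most $m$ interior points of $V$, the $V_i$ containing it in their interior form a weakly contractible poset.
  Then $\colim_i \Emb_{\partial_0}(D, V_i) \simeq \Emb_{\partial_0}(D, V)$ for all $D$ of arity $\le m$.
  This follows by applying \cite[Theorem~A.3.1]{Lur} to configuration spaces.
\end{enumerate}

We also need \cite[Theorem~A]{KK}.
It implies that $\cat F(M) \simeq \cat F(M')$ whenever $M$ and $M'$ are compact manifolds of the same dimension $\ge 5$ and there is a $2$-connected map $M' \to M$ over $\mathrm{BO}$.

\subsection{Hermitian K-theory of parametrized spectra} \label{sec:GW}

We use the framework of Calm\`es et al.\ \cite{CDH1,CDH2,CDH3}.
Let $V$ be a connected anima with a vector bundle $\tau$ of rank $d = 2n$, and let $\sigma$ be the sign representation of $C_2$.
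For compact objects $P$ and $P'$ of $\Sp^V$ we set
\[ \mathrm B(P, P') \coloneqq \map_{V \times V} \bigl( P \boxtimes P', \Delta_! \Sph^{\tau \otimes \sigma} \bigr) \qquad \text{and} \qquad \Qu(P) \coloneqq \mathrm B(P, P)_{hC_2}. \]
For a point $y \in V$ write $\Sph_y \coloneqq y_! \Sph$.
Then $\mathrm B(\Sph_y, \Sph_{y'})$ is the $d$-fold suspension of $\Sph[\Omega_{y,y'} V]$, where $\Omega_{y,y'} V$ is the anima of paths from $y$ to $y'$.

\begin{notation}
  We write $\He(V)$ for the $\infty$-category of pairs $(P, q)$ with $P$ compact and $q \in \Omega^\infty \Qu(P)$.
  A morphism $(P', q') \to (P, q)$ is an \emph{isometry}, i.e.\ a map $f$ together with a path $f^* q \simeq q'$.
  We write $\GW(V)$ for the Grothendieck--Witt spectrum of $\Qu$.
\end{notation}

These constructions are covariantly functorial in $(V, \tau)$.
The \emph{visible} structure $\Qu^v$ of \cite{WW} and \cite[\S 4.4]{CDH1}, which we normalize by tensoring with a Thom spectrum, sits in a fiber sequence
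\begin{equation} \label{eq:visible}
  \Qu(P) \longrightarrow \Qu^v(P) \longrightarrow \map_V(P, \Sph_V).
\end{equation}
For a finite anima $V'$ over $V$, the spectrum $\Qu^v(\Sph_V[V'])$ consists of the genuinely $C_2$-equivariant sections of $\Delta_! \Sph^{\tau \otimes \sigma}$ over $V' \times V'$.
The second map of \eqref{eq:visible} takes geometric fixed points.

By the main theorem of \cite{CDH2} and the algebraic $\pi$-$\pi$ theorem \cite[\S 1.2]{CDH3}, there is a natural fiber sequence
\begin{equation} \label{eq:fundamental}
  \Ath(V)_{hC_2} \longrightarrow \GW(V) \longrightarrow \Sigma^{-d} \Lth \bigl( \ZZ[\pi_1 V], w_1(\tau) \bigr)
\end{equation}
where $\Ath(V)$ is the connective K-theory of the compact objects of $\Sp^V$.
The composite of the first map with the forgetful map $\GW(V) \to \Ath(V)^{hC_2}$ is the norm.

Lastly we recall the weight theorem of Hebestreit--Steimle \cite{HS}.
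Consider the anima of those unimodular $(P, q)$ for which $P$ is a retract of a finite sum of copies of $\Sigma^n \Sph_y$.
Its group completion with respect to the orthogonal sum is $\Omega^\infty \GW(V)$.

\section{Limits over punctured manifolds}

In this section, we give criteria for the vanishing of limits indexed by the punctures of a manifold, and use them to prove Theorem~\ref{intro:odd}.

\begin{notation}
  We fix a closed connected $4$-manifold $Y$ and set $\cat Y \coloneqq \Disc(Y)^{\mathrm{op}}$.
  For a finite union $U \subset Y$ of disjoint closed discs, $Y_U$ denotes the complement of the interior of $U$.
\end{notation}

All our constructions are functorial under shrinking $U$ and send isotopy equivalences to equivalences.
We thus consider them as functors on $\cat Y$, and write $\lim_U$ for the limit over $\cat Y$.
Note that $\cat Y$ is weakly contractible and that $Y_U \to Y$ induces an isomorphism on fundamental groups.

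\subsection{Anchored functors}

\begin{definition}
  A functor $R \colon \An \to \An$ is a \emph{multi-point functor} if, for some $m$, it is a colimit of functors $V \mapsto V^j$ with $1 \le j \le m$.
  Let $\cat B$ be an $\infty$-category with a functor to $\cat Y$.
  A functor $F \colon \cat B \to \Sp$ is \emph{anchored} if, for some multi-point functor $R$, the projection
  \[ \Sph[R(Y_U)] \otimes F \longrightarrow F \]
  has a natural section.
\end{definition}

Multi-point functors are closed under non-empty finite products and under homotopy orbits.
The symmetric product $\SP^m(V) = V^m / \Sigma_m$ is an example: it is the colimit of the fixed points $(V^m)^H$ over the orbit category of $\Sigma_m$.
Note that $\SP^m(Y_U)$ is a complex of dimension $4m$.

\begin{observation} \label{obs:anchored}
  The following functors are anchored.
  \begin{enumerate}
    \item[(a)] The colimit over $R(Y_U)$ of a functorial family of parametrized spectra over $R(Y_U)$.
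    The section is induced by the diagonal of $R(Y_U)$.
    \item[(b)] The tensor product of an anchored functor with an arbitrary one.
    \item[(c)] The functor $(E \otimes \bigotimes_a F_a^{\otimes i_a})_{h \prod_a \Sigma_{i_a}}$, for finitely many anchored functors $F_a$, exponents $i_a$ that are not all zero, and a spectrum $E$ with an action of $\prod_a \Sigma_{i_a}$.
    Here one uses the multi-point functor $\prod_a (R_a^{i_a})_{h\Sigma_{i_a}}$.
    \item[(d)] The fiberwise colimit $U \mapsto \colim_{\cat B_U} F$, when $F$ is anchored and $\cat B \to \cat Y$ is a cocartesian fibration.
  \end{enumerate}
\end{observation}

\begin{lemma} \label{lemma:vanishing}
  If $F \colon \cat Y \to \Sp$ is anchored, then $\lim_U F(U) \simeq 0$.
\end{lemma}

\begin{proof}
  It is enough to show that $\lim_U \Sph[R(Y_U)] \otimes F(U)$ vanishes for every multi-point functor $R$ and every $F$.
  Since $\Disc(Y)$ is sifted, this limit agrees with $\lim_{U'} \lim_U \Sph[R(Y_U)] \otimes F(U')$.
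  For a given $R$ we can thus assume that $F$ is constant at a spectrum $E$.

  First let $R$ be the identity.
  The cofiber of $\Sph[Y_U] \otimes E \to \Sph[Y] \otimes E$ is the product of the spectra $\Sph^{T_y Y} \otimes E$ over the discs of $U$.
  By (M1), its limit is the spectrum of sections of $\Sph^{TY} \otimes E$ over $Y$.
  The map from $\Sph[Y] \otimes E$ to it is an equivalence by Atiyah duality.
  This proves the claim for the identity and all $F$, and hence for $R(V) = V^j$ with $j \ge 1$.

  The functor $U \mapsto \Sph[Y_U^j] \otimes E$ is a tensor product of $j$ functors of degree $\le 1$, so its total fibers vanish in arities $> j$.
  On functors whose total fibers vanish in arities $> m$, the limit agrees with $T_m$, which preserves colimits by (M1).
  The general case follows.
\end{proof}

\subsection{The fiber of the cyclotomic trace}

For an anima $V$, we write $\Kinv(V)$ for the fiber of $\Ath(V) \to \TC(V)$, where $\TC$ is integral topological cyclic homology.
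By the theorem of Dundas--Goodwillie--McCarthy \cite{DGM}, linearization is an equivalence $\Kinv(V) \simeq \Kinv(\ZZ[\pi_1 V])$ for connected $V$.

\begin{lemma} \label{lemma:TC}
  For every connected anima $V$, we have $\lim_U \TC(V \times Y_U) \simeq 0$.
  Hence the maps
  \[ \Kinv(V \times Y) \longleftarrow \lim_U \Kinv(V \times Y_U) \longrightarrow \lim_U \Ath(V \times Y_U) \]
  are equivalences.
\end{lemma}

\begin{proof}
  We have $\THH(V \times Y_U) \simeq \Sph[\Map(S^1, V \times Y_U)]$.
  Evaluation at $1$ shows that this functor is anchored.
  Evaluation at the $p$-th roots of unity shows the same for its homotopy orbits under $C_p$, with $R(Y_U) = (Y_U^p)_{hC_p}$.
  By Lemma~\ref{lemma:vanishing}, the limits of $\THH$ and $\THH_{hC_p}$ vanish.
  Since homotopy fixed points commute with limits, so does the limit of $\THH^{tC_p}$.
  The first claim now follows from the fiber sequence $\TC \to \THH^{hS^1} \to \prod_p (\THH^{tC_p})^{hS^1}$ of Nikolaus--Scholze \cite[Corollary~1.5]{NiS}.
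  It implies that the right-hand map is an equivalence.
  The left-hand map is one because $\Kinv(V \times Y_U)$ is constant in $U$.
\end{proof}

For the $4$-sphere we obtain $\Kinv(V) \simeq \lim_U \Ath(V \times S^4_U)$, naturally in $V$.
Given a vector bundle $\tau$ on $V$, we use this to equip $\Kinv(V)$ with a $C_2$-action.
The action is natural in $(V, \tau)$, and the map $\Kinv(V) \to \Ath(V)$ is equivariant.

\begin{proposition} \label{prop:J}
  Let $\tau$ be a vector bundle of even rank $d$ over $Y$, let $\pi \coloneqq \pi_1(Y)$ and $w \coloneqq w_1(\tau)$, and let $p$ be an odd prime.
  Then
  \[ \bigl( \lim_U \GW(Y_U) \bigr)^\wedge_p \simeq \Sigma^{-d} \Lth(\ZZ\pi, w)^\wedge_p \oplus \bigl( \Kinv(\ZZ\pi)^\wedge_p \bigr)^{hC_2} \]
  and this spectrum depends only on $\pi$, $w$, and $d$ modulo $4$.
\end{proposition}

\begin{proof}
  The norm of $C_2$ is a $p$-adic equivalence.
  Hence \eqref{eq:fundamental} splits naturally after $p$-completion, with first term $(\Ath(Y_U)^\wedge_p)^{hC_2}$.
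  Completion and homotopy fixed points commute with limits, and the third term is constant in $U$.
  The formula thus follows from Lemma~\ref{lemma:TC} for $V = *$, in which both maps are equivariant.

  The duality associated to $\tau$ is the one associated to the zero bundle, followed by tensoring with $\Sph^\tau$.
  The former is compatible with the map $Y \to B\pi$.
  The latter acts on $\Kinv(\ZZ\pi)$ through its linearization, which is an even shift of the orientation module.
  Hence the involution depends only on $(\pi, w)$ up to homotopy, and so does the summand that it fixes.
  Finally, L-theory is $4$-periodic.
\end{proof}

\subsection{A descent criterion}

In this subsection, a \emph{category over $\cat Y$} is a cocartesian fibration $\cat B \to \cat Y$ together with a cocartesian section, and maps are assumed to preserve these sections.
The realizations $|\cat B_U|$ of the fibers then form a functor from $\cat Y$ to pointed animas.

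\begin{definition}
  A left fibration $\cat B' \to \cat B$ of categories over $\cat Y$ is \emph{negligible} if the anima $\lim_U \fib(|\cat B'_U| \to |\cat B_U|)$ is contractible.
\end{definition}

\begin{observation} \label{obs:towers}
  Negligible maps are closed under composition.
  Moreover, suppose that $\cat B' \to \cat B$ factors through a tower $\cdots \to \cat B_1 \to \cat B_0 = \cat B$ of negligible maps, and that the connectivity of the fibers of $\cat B' \to \cat B_j$ tends to infinity.
  Then $|\cat B'_U| \simeq \lim_j |(\cat B_j)_U|$, and hence $\cat B' \to \cat B$ is negligible.
\end{observation}

Given a fiber sequence of spectra $N \to \widetilde N \to \Sph$, we call the fiber of $\Omega^\infty \widetilde N \to \Omega^\infty \Sph$ over $1$ the associated \emph{$N$-torsor}.

\begin{lemma} \label{lemma:torsor}
  Let $\cat B' \to \cat B$ be a left fibration of categories over $\cat Y$.
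  Assume that it is classified by an $N$-torsor $T$, for an anchored functor $N \colon \cat B \to \Sp$ with $2$-connective values.
  Then it is negligible.
\end{lemma}

\begin{proof}
  Consider the functor $\Sp_{/\Sph} \to \Sp$ that sends $\widetilde N$ to $\Sph[T]$.
  Homogeneous functors on $\Sp_{/\Sph}$ are determined by their restrictions to objects with a section \cite[\S 4]{Goo}.
  On those our functor is $N \mapsto \Sph[\Omega^\infty N]$.
  Hence its Goodwillie tower has the layers $(N^{\otimes i})_{h\Sigma_i}$ for $i \ge 0$, naturally in $\widetilde N$.
  A connected torsor has a point, so the tower converges in our situation, with the usual connectivity estimates.

  For $b \in \cat B_U$, let $\Pi(b)$ be the anima of paths in $|\cat B_U|$ from $b$ to the basepoint.
  The fiber of $|\cat B'_U| \to |\cat B_U|$ is $\Phi(U) \coloneqq \colim_{\cat B_U} T \times \Pi$.
  Since $\colim_{\cat B_U} \Pi$ is contractible, $\Phi(U)$ is simply connected.
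  Moreover, $\Sigma^\infty \Phi$ maps with increasing connectivity to the stages $G_j$ of a tower with layers
  \[ F_i(U) \coloneqq \colim_{\cat B_U} \, (N^{\otimes i})_{h\Sigma_i} \otimes \Sph[\Pi] \qquad (i \ge 1). \]
  These are anchored by Observation~\ref{obs:anchored}.

  Let $\partial_k$ be the $k$-th derivative of the identity of pointed animas.
  For $k \ge 1$, the functor $(\partial_k \otimes G_j^{\otimes k})_{h\Sigma_k}$ has a finite filtration whose layers are finite sums of functors as in Observation~\ref{obs:anchored}~(c).
  Its limit over $\cat Y$ thus vanishes by Lemma~\ref{lemma:vanishing}.
  Passing to the limit over $j$, the same holds for $(\partial_k \otimes (\Sigma^\infty \Phi)^{\otimes k})_{h\Sigma_k}$.
  These are the layers of the Goodwillie tower of the identity at $\Phi$, which converges since $\Phi$ is simply connected.
  Hence $\lim_U \Phi(U)$ is contractible.
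\end{proof}

In our application we can only describe the loop spaces of the fibers of $\cat B' \to \cat B$, and only after pulling back to a third category.
The following proposition shows that this is enough.

\begin{proposition} \label{prop:descent}
  Let $\cat W \to \cat B' \to \cat B$ be left fibrations of categories over $\cat Y$ with connected fibers, and let $m \ge 1$ and $s \ge 8m + 1$.
  Assume the following.
  \begin{enumerate}
    \item[(a)] The fibers of $\cat W \to \cat B'$ are $(8m + 2)$-connective.
    \item[(b)] The functor that sends $w \in \cat W$ to the loop space, at the image of $w$, of the fiber of $\cat B' \to \cat B$ is equivalent to $\Omega^\infty \colim_{\SP^m(Y_U)} \cat G_w$.
    Here $\cat G_w$ is an $s$-connective parametrized spectrum over $\SP^m(Y_U)$ that depends functorially on $w$.
  \end{enumerate}
  Then $\cat B' \to \cat B$ is negligible.
\end{proposition}

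\begin{proof}
  The composite $q \colon \cat W \to \cat B$ has $(8m+2)$-connective fibers.
  It is thus essentially surjective and induces equivalences on the $8m$-truncations of mapping animas.
  Spectra concentrated in a fixed interval of degrees $[a, a + 8m]$ have $8m$-truncated mapping animas.
  Consequently:
  \begin{itemize}
    \item[$(*)$] Restriction along $q$ is an equivalence on functors with values in such spectra.
  \end{itemize}

  Write $R \coloneqq \SP^m(Y_U)$, and define functors on $\cat W$ by
  \[ L \coloneqq \colim_R \cat G \qquad \text{and} \qquad N \coloneqq \colim_R \tau_{\le s} \cat G \]
  where the truncation is taken fiberwise.
  Since $R$ has dimension $4m$, the functor $N$ is concentrated in degrees $[s, s + 4m]$, and $\Sph[R] \otimes N$ is concentrated in degrees $[s, s + 8m]$.
  By $(*)$, we have $N \simeq q^* N_0$ for a functor $N_0$ on $\cat B$.
  Again by $(*)$, the section $N \to \Sph[R] \otimes N$ of Observation~\ref{obs:anchored}~(a) descends to $\cat B$.
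  Hence $N_0$ is anchored.

  Let $F \colon \cat B \to \An$ classify $\cat B' \to \cat B$, and set $I \coloneqq \fib(\Sph[F] \to \Sph)$.
  The functor $q^* F$ is pointed, so we have natural maps
  \[ q^* I \simeq \Sigma^\infty q^* F \longleftarrow \Sigma^{\infty + 1} \Omega q^* F \simeq \Sigma^{\infty + 1} \Omega^\infty L \longrightarrow \Sigma L. \]
  Since $L$ is $s$-connective, both become equivalences after applying $\tau_{\le 2s}$.
  As $s + 4m + 1 \le 2s$, the map $\Sigma L \to \Sigma N$ determines a map $\tau_{\le s + 4m + 1} q^* I \to \Sigma N$.
  By $(*)$ it descends, and we obtain a map $I \to \Sigma N_0$.

  Pushing out the fiber sequence $I \to \Sph[F] \to \Sph$ along this map yields a $\Sigma N_0$-torsor $T$ together with a natural map $F \to T$.
  We thus obtain a factorization $\cat B' \to \cat B_1 \to \cat B$ whose second map is negligible by Lemma~\ref{lemma:torsor}.
  By construction, the map $\Omega q^* F \to \Omega q^* T$ is $\Omega^\infty(L \to N)$.
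  It is surjective on $\pi_0$, and its fiber is $\Omega^\infty \colim_R \tau_{\ge s+1} \cat G$.
  Hence $\cat W \to \cat B' \to \cat B_1$ satisfies the hypotheses with $s + 1$ in place of $s$.
  Iterating produces a tower to which Observation~\ref{obs:towers} applies.
\end{proof}

\section{Manifolds and their surgery kernels}

In this section, we prove that the map sending a manifold to its surgery kernel is negligible.
We fix $d = 2n \ge 56$ and a vector bundle $\nu$ of rank $d - 6$ over $Y$.
We set
\[ X \coloneqq D(\nu) \times [0,1]^2, \qquad X_U \coloneqq X|_{Y_U}, \qquad \tau \coloneqq TY \oplus \nu \oplus \RR^2. \]
The part of $\partial X_U$ where the last coordinate is $1$ is the \emph{free face}.
We write $\partial_0 X_U$ for the closure of its complement in $\partial X_U$.
Both map to $Y_U$ by a homotopy equivalence.

\subsection{Moduli of manifolds}

A \emph{$\theta_U$-structure} on a $d$-manifold $V$ is a map $\ell \colon V \to Y_U$ together with a stable isomorphism of $TV$ with $\ell^* \tau$.
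Equivalently, it is a lift of the tangent bundle along $\theta_U \colon Y_U \times_{\mathrm{BO}} \mathrm{BO}(d) \to \mathrm{BO}(d)$.

\begin{definition}
  We write $\cat M(U)$ for the moduli anima of compact $\theta_U$-manifolds $W$ with boundary $\partial X_U$ such that $W \to Y_U$ is $n$-connected.
  We write $\cat M_0(U)$ for the union of the components where $W \to Y_U$ is an equivalence.

  We write $\Man(U)$ for the $\infty$-category of compact $\theta_U$-manifolds whose boundary contains $\partial_0 X_U$, and $\theta_U$-embeddings relative to $\partial_0 X_U$.
  We write $\cat E(U)$ for the union of the components of its core that are hit by $\cat M(U)$.
\end{definition}

Gluing in the two interval directions makes $\cat M(U)$ an $E_2$-monoid with unit $X_U$.
It acts on $\Man(U)$ from the left: $W \cdot V$ is obtained by attaching $V$ to the free face of $W$.
All of this is functorial in $U \in \cat Y$, by gluing on the remaining part of $X$.

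For $W \in \cat M(U)$, the inclusion of the free face is $(n-1)$-connected.
By a theorem of Wall \cite[Theorem~3]{Wal}, $W$ is therefore built from the free face by handles of index $\ge n$.
Dually, it is built from $\partial_0 X_U$ by handles of index $\le n$.

\begin{construction}
  Let $V$ be a compact $\theta_U$-manifold.
  The Pontryagin--Thom collapse of $V \times V$ onto a tubular neighborhood of the diagonal is a $C_2$-equivariant section of $\Delta_! \Sph^{\tau \otimes \sigma}$.
  It thus defines a point of $\Omega^\infty \Qu^v(\Sph_{Y_U}[V])$, whose geometric fixed points are the canonical map $\Sph_{Y_U}[V] \to \Sph_{Y_U}$.
  By \eqref{eq:visible}, its restriction to
  \[ \kappa V \coloneqq \fib \bigl( \Sph_{Y_U}[V] \to \Sph_{Y_U} \bigr) \]
  lifts canonically to $\Omega^\infty \Qu(\kappa V)$.
  We call $\kappa V \in \He(Y_U)$ the \emph{surgery kernel} of $V$.

  This construction is natural in embeddings, lax natural in $U$, and lax symmetric monoidal for disjoint unions.
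  Each gluing operation above comes with an embedding of the disjoint union of the interiors of the pieces into the result.
  It therefore induces a natural isometry from the orthogonal sum of the kernels of the pieces, pushed forward to the new base, to the kernel of the result.
  For $V \in \Man(U)$, the object $\kappa V$ is the cofiber of $\Sph_{Y_U}[\partial_0 X_U] \to \Sph_{Y_U}[V]$, so these isometries are equivalences by excision.
  Hence $\kappa$ is a map of $E_2$-monoids on $\cat M(U)$ and is $\cat M(U)$-equivariant on $\Man(U)$, naturally in $U$.
\end{construction}

For $W \in \cat M(U)$, the object $\kappa W$ is the kernel of a normal map $W \to X_U$ of degree one that is the identity on the boundary.
It is thus unimodular.
Since it is also $n$-connective, it is a retract of a finite sum of copies of $\Sigma^n \Sph_y$.

\begin{definition}
  We write $\Pn(U)$ for the union of the components of the core of $\He(Y_U)$ that are hit by $\cat M(U)$.
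  Let $\cat W_U$ and $\cat P_U$ be the action categories of $\cat M(U)$ acting on $\cat E(U)$ and on $\Pn(U)$, respectively.
  They assemble into categories $\cat W$ and $\cat P$ over $\cat Y$, with the sections given by $X_U$ and $0$.
\end{definition}

The surgery kernel defines a left fibration $\cat W \to \cat P$.
We write $Z \colon \cat P \to \An$ for the functor that classifies it.
For $P \in \cat P_U$, let $\Man(P)$ be the $\infty$-category of objects $V \in \Man(U)$ equipped with an isometry $\kappa V \to P$.
This is a functor of $P \in \cat P$.
The anima $Z(P)$ consists of those objects of $\Man(P)$ that come from $\cat M(U)$ and whose isometry is an equivalence.

\subsection{Connectivity estimates}

We write $\cat D_m(P) \subset \Man(P)$ for the full subcategory on the disjoint unions of $X_U$ with at most $m$ discs.
Here $X_U$ plays the role of the collar.
For $W \in \Man(P)$ we write $E_W$ for the presheaf that it represents.
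We set
\[ t_1 \coloneqq 2n - 2, \qquad t_2 \coloneqq 3n - 2, \qquad t_m \coloneqq (m-1)(2n-2) + 1 \quad \text{for } m \ge 3. \]
Since $n \ge 28$, we have
\begin{equation} \label{eq:slope}
  t_m - mn \ge 8m + 1 \qquad \text{for all } m \ge 1.
\end{equation}
Indeed, the left-hand side is $n - 2$ for $m \le 2$, and it is $(m-2)n - 2m + 3 \ge 26m - 53$ for $m \ge 3$.

\begin{lemma} \label{lemma:estimate}
  Let $W \in Z(P)$, and let $D \in \cat D_m(P)$ have arity $m \ge 1$.
  Then the map $E_W(D) \to T_{m-1} E_W(D)$ has $t_m$-connective fibers.
\end{lemma}

\begin{proof}
  By definition, $E_W(D)$ is a fiber of the map
  \begin{equation} \label{eq:compare}
    \Emb^{\theta_U}_{\partial_0}(D, W) \longrightarrow \Map_{\He}(\kappa D, P).
  \end{equation}
  Let $y_1, \dots, y_m \in Y_U$ be the images of the centers of the discs, so that $\kappa D \simeq \bigoplus_i \Sph_{y_i}$.
  Let $W_y$ be the fiber of $W \to Y_U$ over $y$.
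  It is $n$-connective, and $P_y \simeq \Sigma^\infty W_y$.
  The target of \eqref{eq:compare} is a fiber of the map
  \[ \prod_i \Omega^\infty P_{y_i} \longrightarrow \prod_i \Omega^\infty \Qu(\Sph_{y_i}) \times \prod_{i < j} \Omega^\infty \mathrm B(\Sph_{y_i}, \Sph_{y_j}) \]
  whose own target is $d$-connective.
  In particular the target of \eqref{eq:compare} is connected, so we can assume that $D$ is contained in $W$.
  By induction $T_{m-1} E_W(D)$ is connected.
  It is therefore enough to compare the total fibers of the $m$-cubes on the two sides of \eqref{eq:compare}, at the inclusion.

  For $m = 1$ both sides map to $\Omega^\infty P_y$.
  On the left, this map is the composite of a map to $W_y$ with fiber $\Omega(\mathrm O / \mathrm O(d))$ and the stabilization $W_y \to \Omega^\infty \Sigma^\infty W_y$.
  On the right, its fiber is $\Omega^{\infty + 1} \Qu(\Sph_y)$.
  All three maps are $(2n-1)$-connected, so the fiber of \eqref{eq:compare} is $(2n-2)$-connective.

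  For $m = 2$ the total fiber on the left is the fiber $F$ of $W \setminus \{x\} \to W$.
  It is $(d-1)$-connective, and collapsing onto a disc around $x$ gives an equivalence $\Sigma F \simeq S^d \wedge (\Omega W)_+$.
  The total fiber on the right is $\Omega^{\infty + 1} \mathrm B(\Sph_{y_1}, \Sph_{y_2})$.
  The form on $\kappa W$ is defined by the same collapse, so the map between the total fibers is
  \[ F \longrightarrow \Omega^{\infty + 1} \Sigma^d \Sph[\Omega W] \longrightarrow \Omega^{\infty + 1} \Sigma^d \Sph[\Omega Y_U]. \]
  The first map is $(2d-3)$-connected by the Freudenthal theorem.
  The second is $(3n-2)$-connected, since $\Omega W \to \Omega Y_U$ is $(n-1)$-connected.

  For $m \ge 3$ the cube on the right is cartesian.
  The total fiber on the left is that of the cube of ordered configuration spaces of $W$.
  It is $((m-1)(d-2) + 1)$-connective by the higher Blakers--Massey theorem (cf.\ \cite{GW}).
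\end{proof}

\begin{lemma} \label{lemma:convergence}
  For $W, W' \in Z(P)$, the map $\Map_{\Man(P)}(W, W') \to T_\infty E_{W'}$ is an equivalence, where the limit is taken over $\Disc(W)$.
  This anima is connected.
  In particular $Z(P)$ is connected, and every morphism of $\Man(P)$ between objects of $Z(P)$ is an equivalence.
\end{lemma}

\begin{proof}
  We consider the two sides of \eqref{eq:compare} with $W'$ as the target.
  The Taylor tower of the left-hand side converges to its value at $W$ by (M2), since $\theta_U$-structures form a functor of degree $1$.
  The functors $V \mapsto \map(\kappa V, P)$ and $V \mapsto \mathrm B(\kappa V, \kappa V)$ are twisted relative cohomology of $V$ and $V \times V$.
  By the covering argument of (M3), their values at $W$ agree with $T_m$ for every $m \ge 2$.
  Since $T_m$ preserves colimits of spectra, the same holds for $V \mapsto \Qu(\kappa V)$, and hence for the right-hand side.
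  This proves the first claim.

  By (M1), Lemma~\ref{lemma:estimate}, and \eqref{eq:slope}, every fiber of $T_m E_{W'} \to T_{m-1} E_{W'}$ is $(8m+1)$-connective.
  As $T_0 E_{W'}$ is contractible, the limit is connected.
  Hence there are morphisms in both directions between $W$ and $W'$, and all endomorphisms are homotopic to the identity.
\end{proof}

\subsection{A tower of moduli}

We now refine the Taylor tower to a tower of functors under $Z$.
Restriction exhibits $\PSh(\cat D_m(P))$ as a localization of $\PSh(\Man(P))$.
For $E \in \PSh(\cat D_m(P))$ we write $E \to T_{m-1} E$ for the map to the right Kan extension of its restriction to $\cat D_{m-1}(P)$.
This agrees with the notation of Section~\ref{sec:calculus}.

\begin{construction}
  For $c \ge 0$, let $E \to L_{m,c} E \to T_{m-1} E$ be the factorization into a $(c+1)$-connected map followed by a map with $c$-truncated fibers.
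  Then $L_{m,c}$ is the localization of $\PSh(\cat D_m(P))$ at those $(c+1)$-connected maps that are equivalences in arities $< m$.
\end{construction}

\begin{lemma} \label{lemma:gluing}
  Let $g \colon \Man(P) \to \Man(P')$ be the gluing functor associated to a morphism of $\cat P$.
  Then left Kan extension $g_!$ descends to the localizations $\PSh(\cat D_m(-))$ and $L_{m,c} \PSh(\cat D_m(-))$.
  Hence these are functors on $\cat P$.
\end{lemma}

\begin{proof}
  For $V \in \Man(P)$, consider the submanifolds $gD \subseteq gV$, where $D \subseteq V$ runs through the objects of arity $\le m$.
  They satisfy the hypothesis of (M3).
  Hence $\colim_D E_{gD} \to E_{gV}$ is an equivalence in arities $\le m$.
  It follows that the restriction of $g_! E$ to $\cat D_m(P')$ depends only on the restriction of $E$ to $\cat D_m(P)$, which is the first claim.
  Applied to $m - 1$, it shows that $g_!$ preserves maps that are equivalences in arities $< m$.
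  Since $g_!$ preserves colimits, it also preserves $(c+1)$-connected maps.
  This gives the second claim.
\end{proof}

\begin{definition}
  We write $Z_m(P)$ and $Z_{m,c}(P)$ for the components containing the image of $Z(P)$ in the cores of $\PSh(\cat D_m(P))$ and $L_{m,c} \PSh(\cat D_m(P))$, respectively.
  We write $\cat P_m \to \cat P$ and $\cat P_{m,c} \to \cat P$ for the left fibrations that they classify.
\end{definition}

The endomorphisms of $E_W$ in these two localizations are $T_m E_W$ and $T_m L_{m,c} E_W$.
They are connected by the estimates above, and hence they are the loop spaces of $Z_m(P)$ and $Z_{m,c}(P)$.
We obtain maps
\[ \cat W \longrightarrow \cat P_m \longrightarrow \cdots \longrightarrow \cat P_{m,1} \longrightarrow \cat P_{m,0} \simeq \cat P_{m-1} \]
and we have $\cat P_0 \simeq \cat P$.
The following is a consequence of (M1), Lemmas~\ref{lemma:estimate} and~\ref{lemma:convergence}, and \eqref{eq:slope}.

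\begin{observation} \label{obs:connectivity}
  The fibers of $\cat W \to \cat P_{m,c}$ are $(8m+2)$-connective for all $c$.
  The connectivity of the fibers of $\cat P_m \to \cat P_{m,c}$ tends to infinity with $c$.
  The connectivity of the fibers of $\cat W \to \cat P_m$ tends to infinity with $m$.
\end{observation}

\begin{lemma} \label{lemma:layer}
  For $m, c \ge 1$, the maps $\cat W \to \cat P_{m,c} \to \cat P_{m,c-1}$ satisfy condition~(b) of Proposition~\ref{prop:descent} with $s = 8m + 1$.
\end{lemma}

\begin{proof}
  Let $W \in \cat W$ lie over $P$, and write $E$ for its image in $\PSh(\cat D_m(P))$.
  Consider
  \[ K_W \coloneqq E \times_{L_{m,c-1} E} L_{m,c} E \]
  as an object over and under $E$.
  The loop space in question is the anima of sections of $K_W \to E$.
  Objects over $E$ are presheaves on the objects of $\Disc(W)$ of arity $\le m$.
  As such, $K_W$ is contractible in arities $< m$, and in arity $m$ it is an Eilenberg--MacLane anima of degree $c$.
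  Hence $K_W \simeq \Omega^\infty H_W$ for $H_W \coloneqq \tau_{\le c} \Sigma^\infty K_W$.
  This presheaf of spectra vanishes in arities $< m$, so it is a parametrized spectrum over $B_m(W)$.
  Our loop space is thus $\Omega^\infty \Gamma_c(H_W)$.
  By Lemma~\ref{lemma:estimate}, $H_W$ is $t_m$-connective.

  We now describe the functoriality.
  A morphism $W \to W'$ of $\cat W$ over $g$ induces a map $j \colon B_m(W) \to B_m(W')$ and an equivalence $g_! E \simeq E'$.
  Hence $g_!$ sends spectrum objects over $E$, and their sections, to spectrum objects over $E'$ and their sections.
  On objects that vanish in arities $< m$, this functor is the pushforward $j_!$.
  To see this, let $b \in B_m(W)$ correspond to $D \subset W$.
  The generator $b_! \Sph$ is the total cofiber of the cube of the $\Sph_E[E_{D'}]$, where $D'$ is obtained from $D$ by omitting discs.
  In arities $\le m$, the total cofiber of the corresponding cube for the $gD'$ only retains the embeddings that place exactly one disc in each disc of $D$.
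  So the inclusion of the discs of $D$ into $gD$ identifies it naturally with $j(b)_! \Sph$.
  We obtain functorial maps $\Gamma_c(A) \to \Gamma_c(j_! A)$.
  Applying $g_!$ to the square defining $K_W$ gives a map $g_! K_W \to K_{W'}$, and hence a map $j_! H_W \to H_{W'}$.
  By construction, these two maps together induce the given map of loop spaces.

  The $\theta_U$-structures of the discs define a natural map $\ell \colon B_m(W) \to R$, where $R \coloneqq \SP^m(Y_U)$.
  By the previous paragraph and the projection formula, the functor
  \[ \Sp^R \longrightarrow \Sp, \qquad G \longmapsto \Gamma_c(H_W \otimes \ell^* G) \]
  is natural in $W \in \cat W$, with respect to restriction in the variable $G$.
  It preserves colimits by (M1).
  As for the dualizing spectrum of Klein \cite{Kle}, it is therefore of the form $\colim_R(\cat G_W \otimes G)$ for a unique $\cat G_W \in \Sp^R$, which is functorial in $W$.
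  Taking $G = \Sph_R$ yields $\Gamma_c(H_W) \simeq \colim_R \cat G_W$.
  The fiber of $\cat G_W$ at a point $r$ is $\Gamma_c(H_W \otimes \ell^* r_! \Sph)$.
  It is $(t_m - mn)$-connective by (M1), and thus $(8m+1)$-connective by \eqref{eq:slope}.
\end{proof}

\begin{proposition} \label{prop:negligible}
  The map $\cat W \to \cat P$ is negligible.
\end{proposition}

\begin{proof}
  By Observation~\ref{obs:connectivity} and Lemma~\ref{lemma:layer}, Proposition~\ref{prop:descent} shows that each map $\cat P_{m,c} \to \cat P_{m,c-1}$ is negligible.
  Observation~\ref{obs:towers} then implies the same for each $\cat P_m \to \cat P_{m-1}$, and a second application gives the claim.
\end{proof}

\section{The fiber of embedding calculus}

In this section, we identify the realizations of $\cat W_U$ and $\cat P_U$ and deduce the main result.
We keep the notation of the previous section.
The first lemma is a form of the Weiss fiber sequence \cite{Wei21,Kup}.

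\begin{lemma} \label{lemma:W}
  There is an equivalence $\Omega |\cat W_U| \simeq \cat M_0(U)$, natural in $U$.
\end{lemma}

\begin{proof}
  Let $W, W' \in \cat M(U)$.
  By isotopy extension, a morphism $W \to W'$ of $\Man(U)$ amounts to a $\theta_U$-manifold $C$ with boundary $\partial X_U$ and an identification $W' \cong W \cdot C$.
  If $C \in \cat M_0(U)$, then the morphism induces an equivalence of surgery kernels, so it is an equivalence by Lemma~\ref{lemma:convergence}.
  Conversely, suppose that it is an equivalence.
  Since $W'$ is obtained from $C$ by attaching handles of index $\ge n$, the two have the same fundamental group.
  Excision with local coefficients then shows that the inclusion of the free face of $W$ into $C$ is a homotopy equivalence, so that $C \in \cat M_0(U)$.

  Hence taking complements identifies every fiber of $\cat M(U) \to \cat E(U)$ with $\cat M_0(U)$.
  Left multiplication does not change complements, so it induces equivalences of these fibers.
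  The fiber over $X_U$ is therefore also the fiber of the induced map of homotopy orbits $* \simeq \cat M(U)_{h\cat M(U)} \to \cat E(U)_{h\cat M(U)} = |\cat W_U|$.
\end{proof}

\begin{lemma} \label{lemma:P}
  There is an equivalence $\lim_U \Omega^2 |\cat P_U| \simeq \Omega^{\infty + 2} \lim_U \GW(Y_U)$.
\end{lemma}

\begin{proof}
  Write $\cat M \coloneqq \cat M(U)$ and $\Pn \coloneqq \Pn(U)$.
  The map $\cat M \to \Pn$ of $E_2$-monoids is surjective on components.
  Hence the balanced product $\cat M^\grp \otimes_{\cat M} \Pn$ is a grouplike $E_1$-monoid.
  By the group completion theorem it has the homology of $\Pn^\grp$, and so it is equivalent to $\Pn^\grp$.
  Its homotopy orbits under $\cat M^\grp$ are $|\cat P_U|$.
  We obtain a natural fiber sequence
  \[ \cat M(U)^\grp \longrightarrow \Pn(U)^\grp \longrightarrow |\cat P_U|. \]

  The monoid $\cat M(U)$ contains $X_U \mathbin{\#} (S^n \times S^n)$ with its standard normal structure.
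  The kernel of this manifold is the hyperbolic form on $\Sigma^n \Sph_y$.
  Thus $\Pn(U)$ is a cofinal union of components of the monoid in the weight theorem.
  Hence the natural map $\Pn(U)^\grp \to \Omega^\infty \GW(Y_U)$ is an equivalence on identity components.

  Let $\mathrm{MT}\theta_U$ be the Thom spectrum of the negative of the bundle classified by $\theta_U$.
  By the theorem of Galatius--Randal-Williams \cite[Theorem~1.5]{GRW}, the Pontryagin--Thom map from the telescope of $\cat M(U)$ under connected sum with $S^n \times S^n$ to $\Omega^\infty \mathrm{MT}\theta_U$ is acyclic.
  By the group completion theorem, the natural map of loop spaces $\cat M(U)^\grp \to \Omega^\infty \mathrm{MT}\theta_U$ is therefore an equivalence.
  The spectrum $\mathrm{MT}\theta_U$ is the colimit of a parametrized spectrum over $Y_U$, so it is an anchored functor of $U$.
  By Lemma~\ref{lemma:vanishing}, $\lim_U \cat M(U)^\grp$ is contractible.
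  The claim follows by looping the fiber sequence and passing to the limit.
\end{proof}

\begin{lemma} \label{lemma:F}
  There are equivalences $\cat F(X) \simeq \lim_U \Diff_\partial(X_U) \simeq \lim_U \Omega \cat M_0(U)$.
\end{lemma}

\begin{proof}
  Isotopy extension yields a fiber sequence
  \[ \Diff_\partial(X_U) \longrightarrow \Diff_\partial(X) \longrightarrow \Emb_\partial(X|_U, X) \]
  that is natural in $U$.
  Here embeddings are the identity on $X|_U \cap \partial X$.
  The last term does not change if we replace $X|_U$ by its union $V_U$ with a fixed fiberwise collar of $\partial X$.
  The manifold $V_U$ is obtained from this collar by attaching handles of index $d - 4$.
  By (M2), we thus have $\Emb_\partial(V_U, X) \simeq T_\infty \Emb_\partial(V_U, X)$.
  The $V_U$ satisfy the hypothesis of (M3) for every $m$, so the limit of the right-hand side is $T_\infty \Emb_\partial(X, X)$.
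  This gives the first equivalence.

  The fiber of the natural map $\Omega \cat M_0(U) \to \Diff_\partial(X_U)$ is $\Omega S(U)$, where $S(U)$ is the anima of $\theta_U$-structures on $X_U$ relative to the boundary.
  More precisely, $\Omega \cat M_0(U)$ is the fiber of the orbit map $\Diff_\partial(X_U) \to S(U)$.
  It is thus enough to show that $\lim_U S(U)$ is contractible.
  The anima $S(U)$ consists of the compactly supported sections of a pointed fibration over the interior of $Y_U$, and it is functorial by extension with the basepoint.
  The fibers of this fibration are $(d-4)$-fold loop spaces.
  Its fiberwise Postnikov tower exhibits $S(U)$ as the limit of a natural tower.
  The layers are the infinite loop spaces of compactly supported cochains on $Y_U$ with local coefficients.
  By Poincar\'e duality, these cochain spectra are colimits of parametrized spectra over $Y_U$, and hence are anchored.
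  The claim follows from Lemma~\ref{lemma:vanishing}.
\end{proof}

\begin{theorem} \label{thm:main}
  Let $M$ be a compact connected smooth manifold of even dimension $d \ge 56$.
  Let $Y \to M$ be a $2$-connected map from a closed connected stably parallelizable $4$-manifold, and let $\tau$ be the pullback of $TM$.
  Then
  \[ \fib \bigl( \Diff_\partial(M) \to T_\infty \Diff_\partial(M) \bigr) \simeq \Omega^{\infty + 2} \lim_U \GW(Y_U). \]
\end{theorem}

\begin{proof}
  Since $Y$ has dimension $4 \le d - 6$, there is a vector bundle $\nu$ with $\tau \cong \nu \oplus \RR^6 \cong TY \oplus \nu \oplus \RR^2$.
  For $X = D(\nu) \times [0,1]^2$, the map $X \to Y \to M$ is then a $2$-connected map over $\mathrm{BO}$.
  We obtain equivalences
  \[ \cat F(M) \simeq \cat F(X) \simeq \lim_U \Omega \cat M_0(U) \simeq \lim_U \Omega^2 |\cat W_U| \simeq \lim_U \Omega^2 |\cat P_U| \simeq \Omega^{\infty + 2} \lim_U \GW(Y_U) \]
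  from, in order, \cite[Theorem~A]{KK}, Lemma~\ref{lemma:F}, Lemma~\ref{lemma:W}, Proposition~\ref{prop:negligible}, and Lemma~\ref{lemma:P}.
\end{proof}

\begin{thebibliography}{CDH3}

\bibitem[AF]{AF} D.~Ayala and J.~Francis. \emph{Factorization homology of topological manifolds}. J.~Topol.~8 (2015).

\bibitem[BW]{BW} P.~Boavida de Brito and M.~Weiss. \emph{Spaces of smooth embeddings and configuration categories}. J.~Topol.~11 (2018).

\bibitem[CDH1]{CDH1} B.~Calm\`es, E.~Dotto, Y.~Harpaz, F.~Hebestreit, M.~Land, K.~Moi, D.~Nardin, T.~Nikolaus, and W.~Steimle. \emph{Hermitian K-theory for stable $\infty$-categories I: Foundations}. Selecta Math.~29 (2023).

\bibitem[CDH2]{CDH2} B.~Calm\`es et al. \emph{Hermitian K-theory for stable $\infty$-categories II: Cobordism categories and additivity}. arXiv:2009.07224.

\bibitem[CDH3]{CDH3} B.~Calm\`es et al. \emph{Hermitian K-theory for stable $\infty$-categories III: Grothendieck--Witt groups of rings}. arXiv:2009.07225.

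\bibitem[Cor]{Cor} G.~Corti\~nas. \emph{Infinitesimal K-theory}. J.~Reine Angew.~Math.~503 (1998).

\bibitem[DGM]{DGM} B.~I.~Dundas, T.~G.~Goodwillie, and R.~McCarthy. \emph{The local structure of algebraic K-theory}. Springer, 2013.

\bibitem[DWW]{DWW} W.~Dwyer, M.~Weiss, and B.~Williams. \emph{A parametrized index theorem for the algebraic K-theory Euler class}. Acta Math.~190 (2003).

\bibitem[FTW]{FTW} B.~Fresse, V.~Turchin, and T.~Willwacher. \emph{The rational homotopy of mapping spaces of $E_n$ operads}. arXiv:1703.06123.

\bibitem[GRW]{GRW} S.~Galatius and O.~Randal-Williams. \emph{Homological stability for moduli spaces of high dimensional manifolds.~II}. Ann.~of Math.~186 (2017).

\bibitem[Goo]{Goo} T.~G.~Goodwillie. \emph{Calculus III: Taylor series}. Geom.~Topol.~7 (2003).

\bibitem[GK]{GK} T.~G.~Goodwillie and J.~R.~Klein. \emph{Multiple disjunction for spaces of smooth embeddings}. J.~Topol.~8 (2015).

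\bibitem[GW]{GW} T.~G.~Goodwillie and M.~Weiss. \emph{Embeddings from the point of view of immersion theory: Part~II}. Geom.~Topol.~3 (1999).

\bibitem[HS]{HS} F.~Hebestreit and W.~Steimle. \emph{Stable moduli spaces of hermitian forms}. With an appendix by Y.~Harpaz. arXiv:2103.13911.

\bibitem[Kle]{Kle} J.~R.~Klein. \emph{The dualizing spectrum of a topological group}. Math.~Ann.~319 (2001).

\bibitem[Kra]{Kra} M.~Krannich. \emph{A homological approach to pseudoisotopy theory.~I}. Invent.~Math.~227 (2022).

\bibitem[KK]{KK} M.~Krannich and A.~Kupers. \emph{The Disc-structure space}. Forum Math.~Pi~12 (2024).

\bibitem[Kup]{Kup} A.~Kupers. \emph{Some finiteness results for groups of automorphisms of manifolds}. Geom.~Topol.~23 (2019).

\bibitem[KRW]{KRW} A.~Kupers and O.~Randal-Williams. \emph{On diffeomorphisms of even-dimensional discs}. J.~Amer.~Math.~Soc.~38 (2025).

\bibitem[Lur]{Lur} J.~Lurie. \emph{Higher Algebra}. 2017.

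\bibitem[NS1]{NS1} F.~Naef and R.~Stoll. \emph{A rational model for the fiberwise THH transfer I: Sullivan algebras}. arXiv:2604.02516.

\bibitem[NS2]{NS2} F.~Naef and R.~Stoll. \emph{A rational model for the fiberwise THH transfer II: $A_\infty$-algebras}. arXiv:2604.24709.

\bibitem[NiS]{NiS} T.~Nikolaus and P.~Scholze. \emph{On topological cyclic homology}. Acta Math.~221 (2018).

\bibitem[RW]{RW} O.~Randal-Williams. \emph{Diffeomorphisms of discs}. Proceedings of the International Congress of Mathematicians, 2022.

\bibitem[Wal]{Wal} C.~T.~C.~Wall. \emph{Geometrical connectivity I}. J.~London Math.~Soc.~3 (1971).

\bibitem[Wei99]{Wei99} M.~Weiss. \emph{Embeddings from the point of view of immersion theory: Part~I}. Geom.~Topol.~3 (1999).

\bibitem[Wei21]{Wei21} M.~Weiss. \emph{Rational Pontryagin classes of Euclidean fiber bundles}. Geom.~Topol.~25 (2021).

\bibitem[WW]{WW} M.~Weiss and B.~Williams. \emph{Automorphisms of manifolds and algebraic K-theory: Part~III}. Mem.~Amer.~Math.~Soc.~231 (2014).

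\bibitem[Wil]{Wil} T.~Willwacher. \emph{Models for configuration spaces of points via obstruction theory I}. arXiv:2302.07369.

\end{thebibliography}

\end{document}
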